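\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{notitle}[thm]{}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\bCP{\overline{\mathbb{CP}}{}^2}
\def\Diff{\mathrm{Diff}}
\def\bDiff{\overline{\mathrm{Diff}}}
\def\Homeo{\mathrm{Homeo}}
\def\Tor{\mathrm{Tor}}
\def\SW{\mathrm{SW}}
\def\id{\mathrm{id}}
\def\eps{\varepsilon}

\begin{document}

\title{Seiberg--Witten invariants and uniform limits of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A vanishing theorem for bundles of four-manifolds with $C^0$-small transition maps shows that a topologically trivial diffeomorphism need not be a uniform limit of smoothly trivial ones. It also shows that, in any given degree, the closure of the diffeomorphism group can carry infinitely many independent homotopy classes which die in the homeomorphism group.
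\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed smooth manifold and let $\bDiff(X)\subset\Homeo(X)$ be the group of uniform limits of diffeomorphisms. If $\dim X\neq4$, every homeomorphism isotopic to a diffeomorphism belongs to this group. This is classical in dimensions up to three and is a theorem of M\"uller \cite{Mu} in dimensions five and higher. Two statements follow.
\begin{itemize}
\item[(A)] The inclusion $\bDiff(X)\to\Homeo(X)$ is injective on $\pi_0$ and bijective on the higher homotopy groups.
\item[(B)] A diffeomorphism which is topologically isotopic to the identity is a product of diffeomorphisms arbitrarily $C^0$-close to the identity.
\end{itemize}
To obtain (B), approximate the isotopy at finitely many times.

In dimension four the approximation of individual homeomorphisms is known to fail, see \cite{DS}. That does not decide (A) or (B), and we know of no earlier answer. Can an exotic diffeomorphism be deformed to the identity through uniform limits of diffeomorphisms? Can it be made to move every point very little? Gauge theory seems badly placed to tell, since a $C^0$-small diffeomorphism may distort a metric by an arbitrary amount.

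This article shows that both (A) and (B) fail in dimension four. Fix a Riemannian distance on $X$ and put $\|f\|=\max_x \mathrm{dist}(x,f(x))$. An \emph{$\eps$-atlas} for a smooth bundle with fibre $X$ is a system of local trivializations all of whose transition maps $f$ satisfy $\|f\|<\eps$. The main result is a vanishing theorem for such bundles.

\begin{thm}\label{main}
Let $X$ be a closed, oriented, simply connected four-manifold with an $S^2\times S^2$ summand. For every $n$ there is an $\eps>0$ with the following property. Let $E$ be a smooth $X$-bundle with an $\eps$-atlas over a closed manifold of dimension at most $n$, and let $\mathfrak s$ be a spin$^c$ structure on $X$ with $c_1(\mathfrak s)\neq0$. Then for some fibrewise metric on $E$ the Seiberg--Witten equations for $\mathfrak s$ have no solution on any fibre.

In particular, the Seiberg--Witten and Bauer--Furuta invariants of the family vanish.
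\end{thm}

No bound is imposed on any derivative of the transition maps. The proof uses only that disjoint compact sets stay disjoint when they are moved slightly.

Write $\Diff_0(X)$ for the diffeomorphisms smoothly isotopic to the identity, and $\Tor(X)$ for those acting trivially on homology. For simply connected $X$ the latter are exactly the diffeomorphisms topologically isotopic to the identity \cite{Qu,GGHKP}. Let $N_\eps(X)$ be the group generated by $\Diff_0(X)$ and all diffeomorphisms with $\|f\|<\eps$.

\begin{cor}\label{small}
Let $X=m\CP^2\#n\bCP$, where either
\begin{itemize}
\item $m\geq4$ is even and $n\geq5m+1$, or
\item $m\geq7$ is congruent to $3$ mod $4$ and $n\geq5m+5$.
\end{itemize}
For sufficiently small $\eps$, the group $N_\eps(X)$ has infinite index in $\Tor(X)$. In particular, $\Diff_0(X)$ is not $C^0$-dense in $\Tor(X)$.
\end{cor}

For odd $m$ the integer valued invariants of a diffeomorphism vanish for reasons of dimension. The proof then relies on Bauer's connected sum theorem \cite{Bauer} and on the square of the Hopf map. For even $m$ more can be said: the integer valued invariants are defined for certain homeomorphisms which are not smooth.

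\begin{cor}\label{components}
Let $X$ be as in \ref{small}, with $m$ even. The Seiberg--Witten invariants of diffeomorphisms extend to a locally constant homomorphism on $\bDiff(X)\cap\Homeo_0(X)$, whose image is free abelian of infinite rank. Hence the kernel of $\pi_0\bDiff(X)\to\pi_0\Homeo(X)$ maps onto $\Z^\infty$.
\end{cor}

\begin{cor}\label{higher}
For every $k\geq1$ there is a closed simply connected four-manifold $X$ such that the kernel of
\[\pi_k\bDiff(X)\longrightarrow\pi_k\Homeo(X)\]
has infinite rank.
\end{cor}

The same argument applies to embedded spheres.

\begin{cor}\label{spheres}
Let $X$ be as in \ref{small}, with $m$ even. Then $X$ contains infinitely many topologically isotopic smooth spheres of square zero, no two of which can be made disjoint by a smooth isotopy. In particular, none of them is smoothly isotopic into a tubular neighbourhood of another.
\end{cor}

The exotic diffeomorphisms and families used below are not new. They come from Ruberman \cite{Ru}, Baraglia and Konno \cite{BK1}, and Auckly and Ruberman \cite{AR}. For odd $b^+$, exotic diffeomorphisms of such connected sums were detected with Bauer--Furuta invariants by Baraglia \cite{Ba}. These papers exclude smooth isotopies. What is added here is that the invariants survive $C^0$-small changes, which need not preserve the smooth isotopy class. Indeed, the exotic diffeomorphism of $S^4$ found by Kang, Park and Taniguchi \cite{KPT} can be supported in a ball of arbitrarily small diameter.

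The estimate on a long neck is that of Kronheimer and Mrowka \cite{KM1}. The idea of stretching several disjoint necks over a parameter space is taken from Konno \cite{Ko}. A symplectic counterpart of the question was studied by Jannaud \cite{Ja} with Floer barcodes.

The method needs an essential sphere of square zero, and it does not determine the homotopy type of $\bDiff(X)$. Two remaining problems are stated at the end.

\section{The setup}

From now on all four-manifolds are closed, oriented and simply connected. A spin$^c$ structure $\mathfrak s$ is then determined by its first Chern class. The norm defined above satisfies
\[\|f^{-1}\|=\|f\|,\qquad\|fg\|\leq\|f\|+\|g\|\]
for all homeomorphisms $f$ and $g$. We always take $\eps$ smaller than the injectivity radius of $X$. The transition maps of an $\eps$-atlas are then homotopic to the identity. So the atlas identifies the cohomology of each fibre with that of $X$, and $\mathfrak s$ determines a spin$^c$ structure on each fibre.

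For a connection $A$ on the determinant line bundle and a positive spinor $\phi$, the unperturbed Seiberg--Witten equations are
\[D_A\phi=0,\qquad F_A^+=\sigma(\phi).\]
Here $\sigma(\phi)$ is the imaginary self-dual form corresponding to the trace free part of $\phi\otimes\phi^*$. Its length is $\kappa|\phi|^2$ for a universal constant $\kappa$. Solutions with $\phi=0$ are included. The moduli space has virtual dimension
\[\delta(\mathfrak s)=2d-b^+-1,\]
where $d$ is the complex index of the Dirac operator.

\begin{notitle}\label{integer}
Let $E$ be an $X$-bundle over a sphere $S^{k+1}$ with trivial monodromy on homology, and suppose $b^+(X)>k+2$. If $\delta(\mathfrak s)=-(k+1)$, the signed count of solutions for a generic fibrewise metric and perturbation is an invariant $\SW(E,\mathfrak s)\in\Z$. For other $\mathfrak s$ we set it equal to zero. Only finitely many $\mathfrak s$ contribute. Mapping tori and the clutching construction give homomorphisms
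\[\SW:\Tor(X)\to\bigoplus_{\mathfrak s}\Z,\qquad \SW:\pi_k\Diff(X)\to\bigoplus_{\mathfrak s}\Z\quad(k\geq1),\]
the first of which vanishes on $\Diff_0(X)$, see \cite{Ru,BK1,AR}.

Modulo $2$, the invariant $\SW(f,\mathfrak s)$ is defined for every orientation preserving diffeomorphism $f$ fixing $\mathfrak s$. It is additive under composition and natural under conjugation.
\end{notitle}

\begin{notitle}\label{stable}
If $\mathfrak s$ extends to the vertical tangent bundle, as it always does over a circle, the fibrewise monopole map defines the families Bauer--Furuta invariant \cite{BF,BK2}. This is a stable homotopy class of fibrewise maps, equivariant for the circle group $\T$.

Suppose the unperturbed equations have no solution for some fibrewise metric. Then $\SW(E,\mathfrak s)=0$, because the empty moduli space is regular and contains no reducible. The Bauer--Furuta invariant vanishes as well. Indeed, the monopole map is proper, so it misses a neighbourhood of the zero section. Its finite dimensional approximations then miss the zero section and can be pushed radially to infinity.
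\end{notitle}

The applications use three results from the literature. In the first, $\rho$ is a diffeomorphism of $S^2\times S^2$ which acts as $-1$ on $H^2$ and is the identity on a ball, and $\mathfrak s_0$ is the spin structure.

\begin{thm}[Baraglia--Konno \cite{BK1}]\label{gluing}
If $b^+(M)\geq2$ and $\mathfrak s$ is a spin$^c$ structure on $M$ with $\delta(\mathfrak s)=0$, then on $M\#(S^2\times S^2)$
\[\SW(\id\#\rho,\mathfrak s\#\mathfrak s_0)\equiv\SW(M,\mathfrak s)\mod2.\]
\end{thm}

\begin{thm}[Auckly--Ruberman \cite{AR}]\label{families}
For every $k\geq1$ there is a simply connected $X$ with an $S^2\times S^2$ summand and $b^+(X)>k+2$, together with classes $\alpha_1,\alpha_2,\ldots\in\pi_k\Diff(X)$, such that the $\alpha_i$ vanish in $\pi_k\Homeo(X)$ and the elements $\SW(\alpha_i)$ are linearly independent.
\end{thm}

\begin{thm}[Bauer \cite{Bauer}; for families see \cite{KM2,To}]\label{product}
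The Bauer--Furuta invariant of a fibrewise connected sum of spin$^c$ families is the fibrewise smash product of the invariants of the two families.
\end{thm}

\section{Proof of the vanishing theorem}

A fibre containing one sufficiently long neck $S^2\times S^1\times[0,\ell]$ carries no solution, provided $c_1$ is nonzero on $S^2$. Such a neck can be chosen locally over the base. The local choices will not agree on overlaps, but it is enough that they be \emph{disjoint} there, for then one neck can be lengthened before the other is shortened. An $\eps$-atlas provides disjoint choices.

\subsection{The two estimates}
Let $s$ denote the scalar curvature and put $s_-=\max(-s,0)$.

\begin{lem}\label{upper}
Every solution on a closed Riemannian four-manifold satisfies
\[\int|F_A|^2\leq2\kappa^2\int s_-^2-4\pi^2c_1(\mathfrak s)^2.\]
\end{lem}

\begin{proof}
The Weitzenb\"ock formula and the equations give
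\[\int|\nabla_A\phi|^2+\tfrac s4|\phi|^2+\tfrac14|\phi|^4=0.\]
Thus $\int|\phi|^4\leq\int s_-|\phi|^2$, and the Cauchy--Schwarz inequality yields $\int|\phi|^4\leq\int s_-^2$. It follows that $\int|F_A^+|^2\leq\kappa^2\int s_-^2$. Now use the Chern--Weil identity
\[4\pi^2c_1(\mathfrak s)^2=\int|F_A^+|^2-|F_A^-|^2.\qedhere\]
\end{proof}

A \emph{neck of length $\ell$} is an isometric copy of $S^2\times S^1\times[0,\ell]$, where $S^2$ is the unit sphere and $S^1$ has length one.

\begin{lem}\label{lower}
Suppose the manifold contains a neck of length $\ell$ with $\langle c_1(\mathfrak s),[S^2]\rangle\neq0$. Then every connection on the determinant line bundle satisfies
\[\int|F_A|^2\geq\pi\ell.\]
\end{lem}

\begin{proof}
On each sphere $S^2\times\{pt\}$ of the neck one has
\[(2\pi)^2\leq\Big|\int_{S^2}F_A\Big|^2\leq4\pi\int_{S^2}|F_A|^2.\]
Integrate over $S^1\times[0,\ell]$.
\end{proof}

\subsection{Stretching a system of tubes}
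Let $E\to B$ be a smooth $X$-bundle over a closed manifold, with a spin$^c$ structure $\mathfrak s_b$ on each fibre $E_b$ whose Chern class is locally constant in $b$. A \emph{system of tubes} consists of a finite open cover $\{U_\alpha\}$ of $B$ and smooth fibre preserving embeddings
\[e_\alpha:U_\alpha\times S^2\times D^2\to E\]
subject to two conditions:
\begin{enumerate}
\item The images of the $e_\alpha$ are pairwise disjoint.
\item For $b\in U_\alpha$, the class $c_1(\mathfrak s_b)$ is nonzero on $e_\alpha(\{b\}\times S^2\times\{0\})$.
\end{enumerate}

\begin{prop}\label{tubes}
If $E$ has a system of tubes, then for some fibrewise metric there is no solution on any fibre.
\end{prop}

\begin{proof}
Choose compact sets $K_\alpha\subset\mathrm{int}\,K'_\alpha\subset K'_\alpha\subset U_\alpha$ such that the $K_\alpha$ cover $B$. Choose smooth functions $\chi_\alpha:B\to[0,1]$ which equal $1$ on $K_\alpha$ and are supported in $K'_\alpha$. Fix a closed annulus $S^1\times[0,1]$ in the interior of $D^2$, with coordinates $(\theta,t)$.

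The compact sets
\[C_\alpha=e_\alpha(K'_\alpha\times S^2\times S^1\times[0,1])\]
are pairwise disjoint by (1). A partition of unity therefore gives a fibrewise metric $g$ which equals $g_{S^2}+d\theta^2+dt^2$ on every $C_\alpha$.

Let $\beta\geq0$ be a smooth function with compact support in $(0,1)$ and integral $1$. For $L\geq0$ define $g^L$ to be $g$ outside the sets $C_\alpha$, and on $C_\alpha$ put
\[g^L=g_{S^2}+d\theta^2+\big(1+L\chi_\alpha(b)\beta(t)\big)^2dt^2.\]
This is a smooth fibrewise metric. For $b\in K'_\alpha$, it makes $C_\alpha\cap E_b$ a neck of length $1+L\chi_\alpha(b)$.

Every neck has scalar curvature $2$, and outside the necks the metric has not changed. So the integral of $s_-^2$ over $(E_b,g^L_b)$ does not depend on $L$. Since $B$ is compact, \ref{upper} provides a constant $C$, independent of $b$ and $L$, such that every solution on $(E_b,g_b^L)$ satisfies
\[\int|F_A|^2\leq C.\]
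On the other hand, $b$ lies in some $K_\alpha$. The fibre thus contains a neck of length $1+L$, and (2) and \ref{lower} give $\int|F_A|^2\geq\pi(1+L)$. For large $L$ there is no solution.
\end{proof}

\subsection{A supply of spheres}
The following is a standard use of Norman's trick.

\begin{lem}\label{span}
If $X=X_0\#(S^2\times S^2)$, then $H_2(X;\Q)$ is spanned by finitely many embedded spheres of square zero.
\end{lem}

\begin{proof}
Let $a$ and $b$ be the two factors of $S^2\times S^2$. Take $x\in H_2(X_0;\Z)$ of even square; such classes span $H_2(X_0;\Q)$. Since $X_0$ is simply connected, $x$ is represented by an immersed sphere with transverse double points. Join it to $b$ by a tube. The resulting sphere meets each parallel copy of $a$ in exactly one point.

Remove each double point by tubing one of its sheets, along the other sheet, into a separate parallel copy of $a$. This gives an embedded sphere in a class $x+b+ka$, of square $x^2+2k$. It still meets the unused parallel copies of $a$ once. Resolving its intersection with such a copy, given either orientation, produces an embedded sphere for which $k$ has changed by $\pm1$. After finitely many steps the square is zero. These spheres, together with $a$ and $b$, span $H_2(X;\Q)$.
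\end{proof}

\subsection{From an atlas to a system of tubes}

\begin{proof}[Proof of \ref{main}]
Let $S_1,\ldots,S_r$ be spheres as in \ref{span}. Each $S_i$ has a tubular neighbourhood $S^2\times D^2$. Taking $n+1$ disjoint closed discs in $D^2$, we get pairwise disjoint closed tubes
\[T_{i,0},\ldots,T_{i,n}\subset X,\]
each a copy of $S^2\times D^2$ with core homologous to $S_i$. Choose $\eps$ smaller than the injectivity radius and smaller than every distance between tubes $T_{i,j}$ and $T_{i,j'}$ with $j\neq j'$.

Let $E\to B$ have an $\eps$-atlas. As $c_1(\mathfrak s)\neq0$, there is an index $i$ with $\langle c_1(\mathfrak s),[S_i]\rangle\neq0$. Triangulate $B$. For a simplex $\tau$, let $U_\tau$ be the open star of its barycentre in the barycentric subdivision. If the triangulation is fine enough, each $U_\tau$ lies in the domain of a chart $\psi_\tau$ of the atlas. Define $e_\tau$ as the restriction of $\psi_\tau$ to
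\[U_\tau\times T_{i,\dim\tau}.\]

Suppose $\tau\neq\tau'$ and $b\in U_\tau\cap U_{\tau'}$. Then one simplex is a proper face of the other, so $\dim\tau\neq\dim\tau'$. The transition map $\psi_{\tau',b}^{-1}\psi_{\tau,b}$ moves each point by less than $\eps$. Hence it carries $T_{i,\dim\tau}$ to a set disjoint from $T_{i,\dim\tau'}$. This is condition (1). Condition (2) holds by the choice of $i$. The theorem follows from \ref{tubes} and \ref{stable}.
\end{proof}

\section{Applications and Problems}

We first describe two sources of $\eps$-atlases.

\begin{lem}\label{torus}
The mapping torus of any $h\in N_\eps(X)$ has an $\eps$-atlas.
\end{lem}

\begin{proof}
The subgroup $\Diff_0(X)$ is normal, so $h$ is smoothly isotopic to a product $h_r\cdots h_1$ with $\|h_i\|<\eps$. By inserting identities we may assume $r\geq3$. Cover the circle by $r$ arcs of which only cyclically consecutive ones meet, and glue the trivial bundles over them by the maps $h_i$. The resulting bundle has an $\eps$-atlas and monodromy $h_r\cdots h_1$. It is therefore isomorphic to the mapping torus of $h$.
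\end{proof}

\begin{lem}\label{clutch}
Let $k\geq1$, and suppose $F:S^k\to\Diff(X)$ is nullhomotopic in $\bDiff(X)$. Then the bundle $E\to S^{k+1}$ with clutching map $F$ has an $\eps$-atlas for every $\eps>0$.
\end{lem}

\begin{proof}
Use the identity on one hemisphere and the nullhomotopy on the other. This gives homeomorphisms $h_b:X\to E_b$, depending continuously on $b\in S^{k+1}$, with the following property. For every smooth local trivialization $\varphi$, the map $b\mapsto\varphi_b^{-1}h_b$ is continuous and takes values in $\bDiff(X)$.

Given $b_0$, choose such a trivialization near $b_0$ and a diffeomorphism $u$ with $\|h_{b_0}^{-1}\varphi_{b_0}u\|<\eps/2$. This is possible because $\varphi_{b_0}^{-1}h_{b_0}$ is a limit of diffeomorphisms in the topological group $\Homeo(X)$. Put $\psi_b=\varphi_bu$. By continuity, $\|h_b^{-1}\psi_b\|<\eps/2$ on a neighbourhood of $b_0$. For two charts $\psi$ and $\psi'$ obtained in this way,
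\[\|\psi_b'^{-1}\psi_b\|\leq\|h_b^{-1}\psi'_b\|+\|h_b^{-1}\psi_b\|<\eps.\qedhere\]
\end{proof}

Next we recall the diffeomorphisms of \cite{Ru,BK1}, in the form needed here.

\begin{prop}\label{examples}
Let $Z=2\ell\,\CP^2\#(10\ell+j)\bCP$ with $\ell\geq2$ and $j\geq1$. For each $p\geq1$ there is an $f_p\in\Tor(Z)$ such that $\SW(f_p,\mathfrak s)$ is odd for at least $p$ spin$^c$ structures $\mathfrak s$. Consequently, the reductions mod $2$ of the elements $\SW(f_p)$ span a vector space of infinite dimension.
\end{prop}

\begin{proof}
Let $E(\ell)_p$ be the simply connected elliptic surface of Euler characteristic $12\ell$ with one fibre of multiplicity $p$. Its Seiberg--Witten series is
\[(t^p-t^{-p})^{\ell-2}\,(t^{p-1}+t^{p-3}+\dots+t^{1-p}),\]
where $t$ corresponds to the class of that fibre \cite{FS}. The $p$ highest terms have coefficient $1$. Put
\[M_p=E(\ell)_p\#j\bCP,\qquad M=(2\ell-1)\CP^2\#(10\ell-1+j)\bCP.\]
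By the blowup formula, $M_p$ has odd invariant for at least $p$ spin$^c$ structures of virtual dimension zero. The invariants of $M$ vanish. The intersection forms of $M_p$ and $M$ are odd and indefinite, with the same rank and signature, so we may fix an isometry $\iota_p$ between them.

For a non-spin simply connected manifold, connected sum with $S^2\times S^2$ is the same as connected sum with $\CP^2\#\bCP$. Moreover, $E(\ell)_p\#\CP^2$ is a connected sum of copies of $\CP^2$ and $\bCP$, see \cite{Go}. Hence there is a diffeomorphism
\[\varphi_p:M_p\#(S^2\times S^2)\to M\#(S^2\times S^2)=Z.\]
Every isometry of $H_2(Z)$ is induced by a diffeomorphism \cite{Wa}, so we may assume that $\varphi_p$ induces $\iota_p\oplus\id$. Then
\[f_p=\varphi_p\,(\id\#\rho)\,\varphi_p^{-1}\,(\id\#\rho)^{-1}\]
acts trivially on homology. By \ref{integer} and \ref{gluing},
\[\SW(f_p,\iota_p\mathfrak s\#\mathfrak s_0)\equiv\SW(M_p,\mathfrak s)+\SW(M,\iota_p\mathfrak s)\equiv\SW(M_p,\mathfrak s)\mod2\]
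whenever $\delta(\mathfrak s)=0$. This proves the first claim. The second follows because a finite dimensional space of finitely supported functions has bounded supports.
\end{proof}

The manifolds in \ref{small} have an $S^2\times S^2$ summand and are not spin. So \ref{main} applies to all of their spin$^c$ structures.

\begin{proof}[Proof of \ref{small}]
Choose $\eps$ from \ref{main} for one dimensional bases. Then $N_\eps(X)\subset\Tor(X)$. The group $N_\eps(X)$ contains the $C^0$-closure of $\Diff_0(X)$ in $\Diff(X)$, so only the claim about the index needs proof.

Suppose $m$ is even. Then $X$ is one of the manifolds $Z$ of \ref{examples}. By \ref{torus} and \ref{main}, the homomorphism $\SW$ vanishes on $N_\eps(X)$. Its image is infinite by \ref{examples}, and the claim follows.

Suppose $m=2\ell+3$ with $\ell\geq2$ even. Let $K$ be the K3 surface. Since $K\#\CP^2\cong4\CP^2\#19\bCP$, we can write $X=Z\#K$ with $Z$ as in \ref{examples}. After isotopies, all $f_p$ are the identity on a common ball. Pass to an infinite set of indices for which the $\SW(f_p)$ are distinct mod $2$. We claim that the diffeomorphisms $f_p\#\id$ then lie in distinct cosets of $N_\eps(X)$.

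Let $f=f_pf_q^{-1}$ with $p\neq q$, and choose $\mathfrak s$ such that $\SW(f,\mathfrak s)$ is odd. Then $\delta(\mathfrak s)=-1$ and $b^+(Z)=2\ell$, so the Dirac index is $d=\ell$. The complex index bundle over the circle is trivial. The bundle of harmonic self-dual forms is trivial as well, because $f$ acts trivially on homology. After choosing trivializations, the Bauer--Furuta invariant of the mapping torus of $f$ lies in the group of stable equivariant maps
\[\{S^1_+\wedge S^{\C^d},\,S^{2d}\}^\T\cong\pi_s^{2d-1}(S^1\times\CP^{d-1})\cong\Z.\]
The first isomorphism comes from the cofibre sequence $S(\C^d)_+\to S^0\to S^{\C^d}$ and the vanishing of the equivariant stable stems in negative degrees. The second is Hopf's theorem, with generator the collapse onto the top cell. Under these isomorphisms the invariant is $\pm\SW(f,\mathfrak s)$, see \cite{BK2}.

Now forget the action of $\T$. The generator becomes the collapse $S^1_+\to S^1$, smashed with the suspension of the composite
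\[S^{2d-1}\to\CP^{d-1}\to S^{2d-2}.\]
For even $d$ this composite is stably the Hopf map $\eta$, and the invariant of $K$ with its spin structure is also $\eta$ \cite[Proposition 4.4 and its proof]{Bauer}. Since $\SW(f,\mathfrak s)$ is odd, \ref{product} shows that the invariant of the mapping torus of $f\#\id$ is, nonequivariantly, the collapse $S^1_+\to S^1$ smashed with $\eta^2$. The collapse splits stably and $\eta^2\neq0$, so this class is nonzero. By \ref{torus} and \ref{main}, the diffeomorphism $f\#\id$ does not belong to $N_\eps(X)$.
\end{proof}

\begin{proof}[Proof of \ref{components}]
Put $G=\bDiff(X)\cap\Homeo_0(X)$ and take $\eps$ as in the previous proof. The group $\Tor(X)$ is contained in $G$. It is dense in $G$, because a diffeomorphism close to an element of $G$ is homotopic to the identity.

For $h\in G$ choose $f\in\Tor(X)$ with $\|h^{-1}f\|<\eps/2$, and define $\SW(h)=\SW(f)$. If $f'$ is another choice, then $\|f^{-1}f'\|<\eps$ and so $\SW(f')=\SW(f)$. The extension is thus well defined. It is locally constant, since the same $f$ serves for all elements near $h$. It is a homomorphism by continuity and density.

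Its image is a subgroup of the free abelian group $\bigoplus_{\mathfrak s}\Z$, and it has infinite rank by \ref{examples}. Finally, the kernel of $\pi_0\bDiff(X)\to\pi_0\Homeo(X)$ is the group of path components of $G$, on each of which $\SW$ is constant.
\end{proof}

\begin{proof}[Proof of \ref{higher}]
Take $X$ and the classes $\alpha_i$ from \ref{families}. They span a free abelian subgroup $P\subset\pi_k\Diff(X)$ of infinite rank, on which $\SW$ is injective.

Suppose $\alpha\in P$ vanishes in $\pi_k\bDiff(X)$. By \ref{clutch} and \ref{main}, we have $\SW(\alpha,\mathfrak s)=0$ whenever $c_1(\mathfrak s)\neq0$. At most one spin$^c$ structure has $c_1=0$. So the kernel of $P\to\pi_k\bDiff(X)$ has rank at most one, and the image has infinite rank. This image vanishes in $\pi_k\Homeo(X)$.
\end{proof}

\begin{proof}[Proof of \ref{spheres}]
Let $S$ be a sphere of square zero, and let $g\in\Tor(X)$ satisfy $g(S)\cap S=\emptyset$. We first show that
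\begin{equation}\label{disjoint}
\SW(g,\mathfrak s)=0\quad\text{whenever}\quad\langle c_1(\mathfrak s),[S]\rangle\neq0.
\end{equation}
Choose a tube $T$ around $S$ with $g(T)\cap T=\emptyset$, and a parallel tube $T'$ disjoint from $T$. Write the mapping torus as the quotient of $X\times\R$ by $(x,t+1)\sim(g(x),t)$. The images of
\[T\times(-0.1,0.4),\qquad T'\times(0.3,0.7),\qquad T\times(0.6,1.1)\]
form a system of tubes, so \eqref{disjoint} follows from \ref{tubes}.

Every class $c_1(\mathfrak s)$ is nonzero on one of the finitely many spheres of \ref{span}. By \ref{examples}, one of these spheres, say $S$, therefore has the following property: for $p$ in an infinite set of indices, the functions $\SW(f_p,\cdot)$ are pairwise distinct on the set of $\mathfrak s$ with $\langle c_1(\mathfrak s),[S]\rangle\neq0$.

The spheres $f_p(S)$ are topologically isotopic. Suppose $f_p(S)$ could be isotoped off $f_q(S)$ for two such indices $p\neq q$. By isotopy extension there would be a $u\in\Diff_0(X)$ such that $g=f_q^{-1}uf_p$ satisfies $g(S)\cap S=\emptyset$. But $\SW(g)=\SW(f_p)-\SW(f_q)$, which contradicts \eqref{disjoint}.

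For the last claim, note that a sphere inside a tubular neighbourhood of $f_q(S)$ misses some parallel copy of $f_q(S)$.
\end{proof}

Two questions remain open. The first concerns the hypothesis of \ref{main}. Kronheimer and Mrowka \cite{KM2} proved that the Dehn twist along the neck of $K\#K$ is not smoothly isotopic to the identity. This manifold contains no essential sphere of square zero, so our argument does not apply to it.

\begin{problem}
Does the Dehn twist on $K\#K$ belong to $N_\eps(K\#K)$ for every $\eps>0$? Are the integer valued invariants $\SW(f,\mathfrak s)$ locally constant in the $C^0$-topology on every simply connected four-manifold with $b^+>2$?
\end{problem}

A diffeomorphism supported in a ball is smoothly isotopic to arbitrarily small ones. The second question asks for the converse.

\begin{problem}
Let $X$ be simply connected. Is every element of $\bigcap_{\eps>0}N_\eps(X)$ smoothly isotopic to a diffeomorphism supported in a ball?
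\end{problem}

\end{document}
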